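# The Fermat equation over number fields and regular primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field of degree $d$ and $p\ge5$ a prime. Kraus proved the second case of Fermat's Last Theorem over $K$ when $p$ is inert in $K$ and does not divide the class number of $K(\mu_p)$. For $d\le p-2$, we replace both hypotheses by the regularity of $p$, a condition that does not involve $K$. The bound $p-2$ is optimal, even for inert $p$. If $p$ is regular, $d\le (p-1)/2$, and either $p$ is inert or $6\nmid d$, we solve the Fermat equation over $K$ completely. In arbitrary degree, we extend Kraus's theorem to unramified primes, and we show that his hypotheses also settle the first case for large classes of fields.

## Introduction

Fix a prime $p\ge 5$ and a number field $K$ of degree $d$. We study the equation
$$a^p+b^p+c^p=0,\qquad a,b,c\in K^*.$$
It has the solution $(1,\zeta_3,\zeta_3^2)$ whenever $K$ contains a primitive cube root of unity $\zeta_3$. We say that $K$ *satisfies* $(F_p)$ if every solution is proportional to one of this form. When $\sqrt{-3}\notin K$, this is Fermat's Last Theorem over $K$ for the exponent $p$.

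Following Kraus [7], call $p$ *$K$-regular* if it is prime to the class number of $K(\mu_p)$. Thus "regular" means $\mathbb Q$-regular. Kraus proved the second case for $K$-regular primes inert in $K$. Hao and Parry [4] had treated split primes in quadratic fields. The modular method gives results over many totally real fields (see [2]).

Debarre and Klassen [1] asked whether all solutions of degree at most $p-2$ satisfy $a+b+c=0$. This is known for $p=5$ and $7$ ([6], [13]). Gross and Rohrlich [3] proved $(F_p)$ for $d\le(p-1)/2$ and $p\le 11$. The quadratic solutions are also known for $p=13$ and $19$ ([14], [10]).

We obtain results of this type for every regular prime. Our starting point is McCallum's work [8], [9] on rational points. He computed $p$-adic integrals on quotients of the Fermat curve and compared them with the descent map, which led to a new proof of the second case over $\mathbb Q$ for regular primes. Section 5 is a version of his idea, proved here in the form we need. We apply it to divisors, as in Chabauty's method for symmetric powers, due to Klassen and Siksek (see [12]). The new step is to use all $p-2$ quotients together, treating the parameter that indexes them as a variable.

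## 1. Statement of the results

The second case is the assertion that no $a,b,c\in O_K$ satisfy
$$a^p+b^p+c^p=0,\qquad abc\ne0,\qquad abO_K+pO_K=O_K,\qquad p\mid c.\tag{1}$$

**Theorem 1.** *The system (1) has no solution in either of the following situations:*

*(a) $p$ is regular and $d\le p-2$;*

*(b) $p$ is $K$-regular and unramified in $K$.*

*For every $p$, it has a solution over some field of degree $p-1$ in which $p$ is inert.*

**Theorem 2.** *Suppose that $p$ is regular and $d\le (p-1)/2$. If $p$ is inert in $K$, or if $6\nmid d$, then $K$ satisfies $(F_p)$. More generally, it suffices that no subfield of $K$ have a group of automorphisms isomorphic to $S_3$.*

**Theorem 3.** *Suppose that $p$ is $K$-regular and inert in $K$. Then $K$ satisfies $(F_p)$ in each of the following cases:*

*(a) $p\nmid d$, and either $d$ is odd or $p\equiv1 \pmod 3$;*

*(b) $K$ is totally real;*

*(c) $K$ is a CM field.*

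*In (a), "regular" may replace "$K$-regular" if $d\le p-2$. In (b), "unramified" may replace "inert".*

Cases (b) and (c) cover every Galois field $K$, since an inert prime forces the Galois group to be cyclic. The following consequences are immediate.

**Corollary.** *Let $p\geq 5$ be regular.*

*1) Fermat's Last Theorem for the exponent $p$ holds over every quadratic field other than $\mathbb Q(\sqrt{-3})$. If $p\ge11$, every field of degree at most $5$ satisfies $(F_p)$.*

*2) If $p\equiv 1\pmod 3$, the least degree of a field in which $p$ is inert and over which Fermat's Last Theorem fails for the exponent $p$ is exactly $p-1$.*

We do not answer the question of Debarre and Klassen in full. Under Kraus's hypotheses, we leave the first case undecided for fields that are neither totally real nor CM, when $p\mid d$ or when $d$ is even and $p\equiv2\pmod 3$.

## 2. Notation

Let $\zeta$ generate $\mu_p$. Fix an embedding $\overline{\mathbb Q}\subset\mathbb C_p$, and normalize the valuation by $v(p)=1$. Let $M\subset \mathbb C_p$ be the completion of the maximal unramified extension of $\mathbb Q_p$, and $W$ its ring of integers. Every $z\in M^*$ is the product of a power of $p$, a root of unity and an element $1+pz'$ with $z'\in W$. The formula $\ell(z)=z'\bmod p$ defines a homomorphism $\ell:M^*\to\overline{\mathbb F}_p$, trivial on $p$th powers.

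Let $F$ be the projective curve $a^p+b^p+c^p=0$. Put $x=-a/c$ and $y=-b/c$, so that $x^p+y^p=1$. The *reduction* of a point $P$ is the reduction $\xi(P)\in\mathbb P^1(\overline{\mathbb F}_p)$ of $x(P)$. We extend this to divisors by linearity. The *trivial points*
$$P_0=(0:1:-1),\qquad P_1=(1:0:-1),\qquad P_\infty=(1:-1:0)$$
reduce to $0,1,\infty$. The other values of $\xi$ are called *ordinary*.

The group $S_3$ permutes $a,b,c$. Every point of $F$ lies on the line $a+b+c=0$ modulo the maximal ideal. Hence $S_3$ acts on reductions through the group generated by $\xi\mapsto1/\xi$ and $\xi\mapsto1-\xi$. The fixed points of its $3$-cycles are the roots of $X^2-X+1$. We also put
$$\phi(X)=\frac{1-X^p-(1-X)^p}{p}\in\mathbb Z[X].$$
Modulo $p$, this polynomial has degree $p-1$ and vanishes at $0$ and $1$.

A basis of the regular differentials on $F$ is given by
$$\omega_{ij}=x^iy^j\eta,\qquad \eta=\frac{dx}{xy^p}=-\frac{dy}{yx^p}\qquad(i,j\ge1,\ i+j\le p-1).$$
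For $r\in\mathbb F_p\setminus\{0,1\}$, let $H_r$ be the set of these pairs with $i\equiv r(i+j) \pmod p$, and put
$$\omega_r=\sum_{(i,j)\in H_r}\binom{i+j}{i}\omega_{ij}.$$

For a divisor $D$ of degree $0$, we write $\int_D\omega$ for the $p$-adic abelian integral, defined by the logarithm of the Jacobian. It is additive and functorial in $D$. It vanishes for all regular $\omega$ exactly when the class of $D$ is torsion. Between two points of an open analytic disc, it is computed by termwise integration (see [5], §3).

## 3. Principle of the proofs

If $p$ is regular, the integrals of the $\omega_r$ over a rational divisor vanish to leading order (Proposition 1). Apply this to the difference of two effective divisors with the same reduction. The resulting congruences say that a certain rational function of $r$ has many zeros. If the divisors have small degree, this function has too few poles, and the divisors must be equal (Proposition 2).

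Let $D$ be the sum of the conjugates of a solution. Comparing $D$ with $dP_\infty$ gives Theorem 1(a). For Theorem 2, we apply Kummer's classical argument for the first case to a norm, and find that the ordinary part of the reduction of $D$ is invariant under $S_3$. Proposition 2 then shows that $D$ itself is invariant.

## 4. Preliminary lemmas

Call a nonzero element of a number field *admissible* if its valuation at every prime not above $p$ is divisible by $p$.

**Lemma 1.** *Let $t$ lie in a number field containing $\mu_p$, with $1-t^p$ admissible. Then $(z-t)/(z'-t)$ is admissible for all $z,z'\in\mu_p$.*

*Proof.* Consider a prime not above $p$. If $t$ is not integral there, the quotient is a unit. Otherwise at most one factor of $1-t^p=\prod_z(z-t)$ is a nonunit, and it has the same valuation as $1-t^p$. ∎

**Lemma 2.** *Let $k$ be totally real with $p$ unramified, or CM with $p$ inert, and let $p$ be $k$-regular. Let $\theta\in k(\zeta)$ be admissible, with $\theta\bar\theta=1$. There is an integer $\nu$ such that, under every embedding $k(\zeta)\to M(\zeta)$ fixing $\zeta$, we have $\theta\equiv\kappa\zeta^\nu \pmod p$ for some $\kappa\in W^*$.*

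*Proof.* Complex conjugation fixes each prime of $k(\zeta)$ above $p$, so $\theta$ is a unit at these primes. By $k$-regularity, $\theta=\varepsilon\beta^p$ with $\varepsilon$ a unit. Then $\theta^2=(\varepsilon/\bar\varepsilon)(\beta/\bar\beta)^p$, and $\varepsilon/\bar\varepsilon$ is a root of unity. As $\mu_{p^2}\not\subset k(\zeta)$, the element $\theta$ is $\zeta^\nu$ times a $p$th power, for some $\nu$. A $p$th power in $W[\zeta]$ is congruent modulo $p$ to an element of $W$. ∎

In the ring $W[\zeta]/p$, the only linear relations over $\overline{\mathbb F}_p$ among $1,\zeta,\dots,\zeta^{p-1}$ are the multiples of $1+\zeta+\dots+\zeta^{p-1}=0$.

**Lemma 3.** *Let $g\in\overline{\mathbb F}_p[X]$ have degree $n\le(p-1)/2$, with $g(0)g(1)\ne0$. If $g(\zeta)=\kappa\zeta^\nu g(\zeta^{-1})$ in $W[\zeta]/p$, with $\kappa\in\overline{\mathbb F}_p$, then $g(X)=X^ng(1/X)$.*

*Proof.* Reducing modulo $1-\zeta$ gives $\kappa=1$. Modulo $X^p-1$, the difference $g(X)-X^\nu g(1/X)$ is then a constant multiple of $1+X+\dots+X^{p-1}$. The involution $h(X)\mapsto X^\nu h(1/X)$ negates the former and fixes the latter, so the difference is zero.

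The set of exponents occurring in $g$ is therefore stable under $i\mapsto\nu-i$ modulo $p$. It contains $0$, so we may take $0\le\nu\le n$. It also contains $n$. If $\nu<n$, it would contain $p+\nu-n$, which lies strictly between $n$ and $p$. Hence $\nu=n$. ∎

For each ordinary $\xi$ that is the reduction of a point of $F(W)$, choose such a point $P_\xi=(x_0,y_0)$. Define a parameter $\tau$ at $P_\xi$ by
$$\tau=x,\quad y,\quad 1/x,\quad x/x_0-1,$$
according as $\xi$ is $0$, $1$, $\infty$ or ordinary. Let $\beta_{\xi,n}(\omega)$ be the value at $P_\xi$ of $(d/d\tau)^{n-1}(\omega/d\tau)$.

**Lemma 4.** *Let $P$ be a point of $F$ of degree $m\le p-2$ over $M$, and let $\xi=\xi(P)$. If $\xi$ is ordinary, then $\phi(\xi)=0$ and $P_\xi$ exists. In all cases $v(\tau(P))\ge1/m$, and such a point $P$ is determined by $\xi$ and $\tau(P)$. Moreover*
$$\int_{P-P_\xi}\omega_{ij}=\sum_{n\ge1}\beta_{\xi,n}(\omega_{ij})\frac{\tau(P)^n}{n!},\qquad \beta_{\xi,n}(\omega_{ij})\in W.\tag{2}$$

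*Proof.* Suppose that $\xi$ is ordinary, and lift it to $x_0\in W$. Both $x(P)-x_0$ and $y(P)-(1-x_0)$ have valuation at least $1/m$. Taking $p$th powers gives $v(p\phi(x_0))>1$. Thus $\phi(\xi)=0$, and $1-x_0^p\equiv(1-x_0)^p \pmod{p^2}$ is a $p$th power in $W$.

In all cases $v(\tau(P))$ is positive, hence at least $1/m$. In the four cases, put respectively $z=y,\ x,\ -y/x,\ y/y_0$. The equation of $F$ becomes $z^p=1+Z$, where
$$Z=-\tau^p\quad(\xi=0,1,\infty),\qquad Z=-(x_0/y_0)^p\big((1+\tau)^p-1\big)\quad(\xi\text{ ordinary}).$$
The binomial series $z=(1+Z)^{1/p}$ converges for $v(\tau)>1/(p-1)$ and parametrizes an open disc in $F$. This disc contains $P$, because $\zeta\notin M(P)$. Finally, $\omega_{ij}/d\tau$ lies in the ring $W[\tau,z,z^{-1}]$, which is stable under $d/d\tau$. This proves (2). ∎

**Lemma 5.** *For every $r\in\mathbb F_p\setminus\{0,1\}$, we have in $\mathbb F_p[X]$*
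$$\phi(X)=\sum_{(i,j)\in H_r}\frac1{i+j}\binom{i+j}{i}X^i(1-X)^j.$$

*Proof.* Put
$$\Pi=\prod_{z\in\mu_p}(1-z^{1-r}X-z^{-r}Y)\in\mathbb Z[X,Y],\qquad G=\sum_{H_r}\frac1{i+j}\binom{i+j}iX^iY^j.$$
Up to terms of degree at least $p$, we have $\log\Pi=-pG$. The part of $\Pi$ of degree $p$ is $-X^p-Y^p$. Hence $\Pi\equiv1-pG-X^p-Y^p\pmod{p^2}$. The lemma follows because $\Pi(X,1-X)=0$. ∎

## 5. The differentials $\omega_r$

Fix $r\in\mathbb F_p\setminus\{0,1\}$, and let $s\in\{1,\dots,p-2\}$ satisfy $r(s+1)=1$ in $\mathbb F_p$. The functions $u=x^p$ and $w=xy^s$ map $F$ onto the smooth projective curve
$$C:\quad w^p=u(1-u)^s,$$
of genus $q=(p-1)/2$. Let $J$ be its Jacobian. We keep the names $P_0,P_1$ for the images of these points in $C$. The $\omega_{ij}$ with $(i,j)\in H_r$ descend to a basis of the regular differentials on $C$:
$$\omega_{ij}=g_{ij}(u)\,w^{i-1}dw,\qquad g_{ij}(u)=\frac{(1-u)^{(j-si)/p}}{1-(s+1)u}.$$
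Integrating them gives a homomorphism $\lambda=(\lambda_{ij}):J(M)\to M^q$ whose kernel is the torsion subgroup. The function $f=(1-u)/u$ has divisor $p(P_1-P_0)$.

Let $U$ be the set of points $(u,w)\in C(W)$ with $u\not\equiv0,1,r \pmod p$. Such a point is congruent to $(\xi^p,\xi(1-\xi)^s)$ for a unique $\xi\in\overline{\mathbb F}_p\setminus\{0,1,r\}$. By Hensel's lemma, every such $\xi$ occurs.

**Lemma 6.** *Let $P\in U$ correspond to $\xi$. Then $\lambda(P-P_0)\in W^q$, and modulo $p$ we have*
$$\lambda_{ij}(P-P_0)\equiv\frac{\xi^i(1-\xi)^j}{(i+j)(r-\xi^p)},\qquad \int_{P-P_0}\omega_r\equiv\ell(f(P)).\tag{3}$$

*Proof.* Write $P=(u_0,w_0)$ and $P'=(u_0,\zeta w_0)$. The automorphism $w\mapsto\zeta w$ fixes $P_0$, so
$$(\zeta^i-1)\lambda_{ij}(P-P_0)=\int_{P'-P}\omega_{ij}.$$
Both points lie in the disc $w=w_0z$, $v(z-1)>0$, on which $u$ is a power series in $z^p-1$ with coefficients in $W$. Write $g_{ij}(u)=\sum_k c_k(z^p-1)^k$ with $c_k\in W$. The binomial theorem gives
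$$\int_1^\zeta(z^p-1)^kz^{i-1}dz=(\zeta^i-1)\frac{(-p)^kk!}{i(i+p)\cdots(i+kp)}.$$
So $\lambda_{ij}(P-P_0)$ lies in $W$ and is congruent to $g_{ij}(u_0)w_0^i/i$. This is the first congruence.

Put $\ell_1=\ell(u_0)$ and $\ell_2=\ell(1-u_0)$. The equation of $C$ gives $r\ell_1+(1-r)\ell_2=0$. If $t\in W$ lifts $\xi$, then
$$u_0\equiv t^p(1+p\ell_1),\qquad 1-u_0\equiv(1-t)^p(1+p\ell_2)\pmod{p^2}.$$
Adding these congruences gives $\xi^p\ell_1+(1-\xi^p)\ell_2=\phi(\xi)$. Hence
$$\ell(f(P))=\ell_2-\ell_1=\frac{\phi(\xi)}{r-\xi^p}.$$
The second congruence now follows from the first and Lemma 5. ∎

**Lemma 7.** *Let $J_0\subset J(M)$ be generated by the differences of points of $U$. Then $\lambda(J_0)=W^q$.*

*Proof.* The $q$ rational functions of $\xi$ in the first formula of (3) have derivatives
$$\xi^{i-1}(1-\xi)^{j-1}(r-\xi)/(r-\xi^p).$$
These are linearly independent, since their orders at $0$ are distinct. Consider the sum $\sum_k\lambda(Q_k-P_0)$ for $Q_1,\dots,Q_q\in U$. Modulo $p$, it is a rational map of $(\xi_1,\dots,\xi_q)$ with nonzero Jacobian determinant. Its image therefore contains a dense open subset of $\overline{\mathbb F}_p^{\,q}$. Every vector is a difference of two elements of such a subset, so $\lambda(J_0)$ surjects onto $W^q/pW^q$.

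Now choose the $Q_k$ so that the determinant is nonzero. Move them in their discs by multiplying $w(Q_k)$ by $1+pt_k$, with $t\in W^q$. The sum changes by $p(At+pR(t))$, where $A\in\mathrm{GL}_q(W)$ and $R$ is given by power series with coefficients in $W$ tending to $0$. By Hensel's lemma, $\lambda(J_0)$ contains $pW^q$. ∎

**Proposition 1.** *Let $k$ be a number field such that $p$ is $k$-regular and inert in $k$. Let $D$ be a $k$-rational divisor of degree $0$ on $F$. Suppose that $\int_D\omega_{ij}\in p^NW$ for all $(i,j)\in H_r$, where $N\ge0$. Then there is a unit $\varepsilon$ of $O_k$ such that*
$$p^{-N}\int_D\omega_r\equiv\ell(\varepsilon)\pmod p.$$
*In particular, if $k=\mathbb Q$, then $\int_D\omega_r\in p^{N+1}W$.*

*Proof.* Let $\Omega$ be the maximal pro-$p$ extension of $k(\zeta)$ unramified outside $p$. If an inertia group at $p$ were a proper subgroup of $\mathrm{Gal}(\Omega/k(\zeta))$, it would lie in a normal subgroup of index $p$. As $k(\zeta)$ has only one prime above $p$, it would then have an unramified cyclic extension of degree $p$. This contradicts $k$-regularity. So $\Omega/k$ is totally ramified at $p$, and
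$$\Omega\cap M=k.\tag{4}$$

Let $\Delta\in J(k)$ be the image of $D$. By Lemma 7, there is $E\in J_0$ such that $p^NE-\Delta$ is torsion. Hence, for some $n$ prime to $p$, the point $E'=nE$ has a $p$-power multiple in $J(k)$.

Like $F$, the variety $J$ has good reduction outside $p$. Its $p$-adic Tate module is free of rank one over $\mathbb Z_p[\zeta]$, and $J[1-\zeta]$ is generated by the rational point $P_1-P_0$. Thus the $p$-power torsion points are defined over $\Omega$, and so are all $p$-power division points of $J(k)$. By (4), $E'\in J(k)$.

We now use the standard descent map (see [11]). Evaluating $f$ on divisors defines homomorphisms $J(k)\to k^*/k^{*p}$ and $J(M)\to M^*/M^{*p}$, compatible with each other. Since $J$ has good reduction outside $p$, the values of the first are admissible.

The class number of $k$ is prime to $p$, because $[k(\zeta):k]$ and the class number of $k(\zeta)$ are. Hence $f(E')$ is represented by a power of $p$ times a unit $\varepsilon'$. Lemma 6 gives
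$$\ell(\varepsilon')\equiv\int_{E'}\omega_r=np^{-N}\int_D\omega_r .$$
Take for $\varepsilon$ a suitable power of $\varepsilon'$. ∎

## 6. Divisors with the same reduction

We now let $r$ vary, and put $B_{\xi,n}(r)=\beta_{\xi,n}(\omega_r)\bmod p$.

**Lemma 8.** *Let $1\le n\le p-2$, with $n\le(p-1)/2$ if $\xi$ is ordinary. For $r\ne\xi$, the value $B_{\xi,n}(r)$ is given by a rational function $R_{\xi,n}\in\overline{\mathbb F}_p(r)$ with the following properties.*

*1) It has no pole outside $\xi$, and it vanishes at $\infty$ if $\xi\ne\infty$.*

*2) Its pole at $\xi$ has exact order $n$ if $\xi\in\{0,1\}$, and $2n-1$ if $\xi\notin\mathbb P^1(\mathbb F_p)$. For the other $\xi$, the order is exactly $n-1$ when $n\ge2$.*

*3) We have $R_{\infty,1}=1$. If $\xi\in\mathbb F_p\setminus\{0,1\}$, then $R_{\xi,1}=0$ and $B_{\xi,1}(\xi)\ne0$.*

*Proof.* At $P_0$, $P_1$ and $P_\infty$, the function $\omega_{ij}/d\tau$ is $1+O(\tau^p)$ times
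$$\tau^{i-1},\qquad-\tau^{j-1},\qquad(-1)^j\tau^{p-i-j-1}$$
respectively. So the coefficient of $\tau^{n-1}$ in $\omega_r/d\tau$ is, modulo $p$,
$$\binom{n/r}{n},\qquad-\binom{n/(1-r)}{n},\qquad\binom{nr-1}{n-1}.$$
For the last formula, use $(-1)^j\binom{p-n}{j}\equiv\binom{n+j-1}{n-1}$ with $j\equiv n(r-1)$. In each case the binomial coefficient vanishes when $H_r$ contains no corresponding pair. This proves the lemma for $\xi=0,1,\infty$.

Let $\xi$ be ordinary. The derivation $\partial=xy^p\,d/dx$ preserves the ring $W[x^{\pm1},y^{\pm1}]$ of functions on $F$, and $d/d\tau$ is a unit of this ring times $\partial$. Put
$$\Psi_n(r)=\partial^{n-1}(\omega_r/\eta)(P_\xi)\bmod p .$$
Then $B_{\xi,n}$ is a linear combination of $\Psi_1,\dots,\Psi_n$. The coefficients are independent of $r$, and the last is nonzero. It therefore suffices to prove the assertions for the $\Psi_n$.

Modulo $p$, we have $\partial(x^p)\equiv0$ and, for $(i,j)\in H_r$,
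$$\partial(x^iy^j)\equiv(i+j)(r-x^p)x^iy^j.$$
On the other hand, the derivation
$$\delta=\frac{X(1-X)}{r-X}\,\frac{d}{dX}$$
of $\mathbb F_p(X)$ multiplies $X^i(1-X)^j$ by $i+j$. Lemma 5 thus gives
$$\Psi_n(r)=(r-\xi^p)^{n-1}(\delta^n\phi)(\xi).$$
Since $X(1-X)\phi'(X)=X-X^p$ in $\mathbb F_p[X]$, we have
$$\delta\phi=\frac{r-X^p}{r-X}-1=(r-X)^{p-1}-1.$$
Hence $\Psi_1(\xi)=-1$ if $\xi\in\mathbb F_p$. For $r\neq\xi$, we obtain
$$\Psi_1(r)=\frac{\xi-\xi^p}{r-\xi},\qquad \Psi_n(r)=(r-\xi^p)^n\,\delta^{n-1}\Big(\frac1{r-X}\Big)\Big|_{X=\xi}\quad(n\ge2).\tag{5}$$

By induction on $n\ge2$,
$$\delta^{n-1}\Big(\frac1{r-X}\Big)=\sum_{k=n+1}^{2n-1}\frac{c_k(X)}{(r-X)^k},\qquad c_{2n-1}=1\cdot3\cdots(2n-3)\,X^{n-1}(1-X)^{n-1},$$
where the $c_k$ are polynomials independent of $r$. We have $c_{2n-1}(\xi)\ne0$ because $2n-3<p$. The assertions follow from (5), since $\xi^p=\xi$ exactly when $\xi\in\mathbb F_p$. ∎

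**Proposition 2.** *Let $p$ be regular. Let $D,D'$ be effective $\mathbb Q$-rational divisors on $F$ with the same reduction $\sum m_\xi(\xi)$. Suppose that*
$$m_0+m_1+m_\infty+\sum_{\xi\ \mathrm{ordinary},\ m_\xi>0}(2m_\xi-1)\le p-2,\tag{6}$$
*and that every point $Q$ of $D$ or $D'$ with reduction $\xi$ satisfies*
$$v(\tau(Q))>\frac1{p-m_\xi}.\tag{7}$$
*Then $D=D'$. Condition (7) holds automatically when $m_\xi\le(p-1)/2$.*

*Proof.* The parts $D_\xi,D'_\xi$ reducing to $\xi$ are rational over $M$. Their points therefore have degree at most $m_\xi$ over $M$, and Lemma 4 applies to them. This gives the last assertion.

Suppose that $D\ne D'$. Counting points with multiplicity, put
$$s_{\xi,n}=\sum_{Q\in D_\xi}\tau(Q)^n-\sum_{Q\in D'_\xi}\tau(Q)^n\in W.$$
By Newton's identities, the $s_{\xi,n}$ with $1\le n\le m_\xi$ are not all zero. Let $N$ be the least of their valuations, taken over all $\xi$. We claim that
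$$v(s_{\xi,n}/n!)>N\qquad\text{for }n>m_\xi.\tag{8}$$

Fix $\xi$ with $m=m_\xi>0$. By (7), the numbers $v(\tau(Q))$ have a lower bound $\rho>1/(p-m)$. Let $A(T)$ and $B(T)$ be the products of the $1-\tau(Q)T$ over $D_\xi$ and $D'_\xi$. Since $m<p$, Newton's identities give $A\equiv B\pmod{p^N}$. We have
$$\sum_{n\ge1}s_{\xi,n}T^n=\frac{(A-B)\,TB'-B\,T(A-B)'}{AB}.$$
Consider the valuation $\sum c_nT^n\mapsto\inf_n(v(c_n)-n\rho)$. It is nonnegative on $A^{\pm1}$, $B^{\pm1}$ and $TB'$. It is at least $N-m\rho$ on $A-B$ and $T(A-B)'$. Hence
$$v(s_{\xi,n})\ge N+(n-m)\rho.$$
This proves (8) for $n<p$. For $n\ge p$, it suffices to note that
$$(n-m)\rho>1+\frac{n-p}{p-1}=\frac{n-1}{p-1}\ge v(n!).$$

For $n\le m_\xi$, let $e_{\xi,n}$ be the reduction of $p^{-N}s_{\xi,n}/n!$. These elements are not all zero. By (2) and (8), every $\int_{D-D'}\omega_{ij}$ lies in $p^NW$. Proposition 1, with $k=\mathbb Q$, then gives
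$$\sum_\xi\sum_{n=1}^{m_\xi}e_{\xi,n}B_{\xi,n}(r)=0\qquad\text{for all }r\in\mathbb F_p\setminus\{0,1\}.\tag{9}$$

Put $R=\sum e_{\xi,n}R_{\xi,n}$, and let $t$ be the number of $\xi\in\mathbb F_p\setminus\{0,1\}$ with $m_\xi>0$. By (9), $R$ has at least $p-2-t$ zeros in $\mathbb F_p$. By Lemma 8 and (6), its denominator has degree at most $p-2-m_\infty-t$, and $R=O(r^{m_\infty-1})$ at infinity. Its numerator thus has degree at most $p-3-t$. So $R=0$.

Comparing the orders of the poles at each $\xi$ shows that $e_{\xi,n}=0$ whenever $R_{\xi,n}$ has a pole. Then $R=e_{\infty,1}$ if $m_\infty>0$, so this coefficient vanishes too. There remain the $e_{\xi,1}$ with $\xi\in\mathbb F_p\setminus\{0,1\}$. Each vanishes by (9) with $r=\xi$. This is a contradiction. ∎

## 7. Proof of Theorem 1

**Part (a).** Let $P\in F(K)$ come from a solution of (1). Let $D$ be the sum of its images under the $d$ embeddings of $K$. Each image reduces to $\infty$, and $\tau=-c/a$ has valuation at least $1$ there. Since $d\le p-2$, Proposition 2 applies to $D$ and $dP_\infty$. Hence $c=0$, a contradiction.

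**Part (b).** We use the Kummer descent of [7], rewritten in terms of one ratio, with heights in place of Faltings' theorem. Put $L=K(\zeta)$ and $L_0=K(\zeta+\zeta^{-1})$. For every prime $\mathfrak P\mid p$ of $L$, we have $v_{\mathfrak P}(1-\zeta)=1$. Let $S$ be the set of $u\in L_0$ such that $u$ and $u-1$ are admissible in $L$ and
$$n(u):=\min_{\mathfrak P\mid p}v_{\mathfrak P}(u-1)>2p.$$
A solution of (1) gives the element $-(a/b)^p$ of $S$, since $p(p-1)>2p$.

Let $u\in S$. The extension $L(\sqrt[p]u)/L$ is unramified outside $p$ and split above $p$, hence trivial. Taking norms to $L_0$, we find that $u=t^p$ with $t\in L_0$. The completions of $L_0$ above $p$ do not contain $\zeta$, so $t$ is given there by the binomial series. Thus
$$v_{\mathfrak P}(t-1)=v_{\mathfrak P}(u-1)-(p-1).$$

Put $\pi_k=(1-\zeta^k)(1-\zeta^{-k})$ and
$$u'=\frac{\pi_2(t-\zeta)(t-\zeta^{-1})}{\pi_1(t-\zeta^2)(t-\zeta^{-2})}\in L_0,\qquad\text{so that}\qquad u'-1=\frac{(\pi_2-\pi_1)(t-1)^2}{\pi_1(t-\zeta^2)(t-\zeta^{-2})}.$$
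The elements $\pi_1$, $\pi_2$ and $\pi_2-\pi_1=-\zeta^{-2}(1-\zeta)(1-\zeta^3)$ are associates. By Lemma 1, $u'$ and $u'-1$ are admissible. Moreover
$$n(u')=2n(u)-2p>n(u).$$
So $u'\in S$, and iteration produces infinitely many elements of $L_0$.

The logarithmic heights satisfy $h(u')\le\frac2p h(u)+O(1)$, with a constant depending only on $p$. These elements therefore have bounded height, contrary to Northcott's theorem.

**Degree $p-1$.** Let $g\in\mathbb Z$ be a primitive root modulo $p$. We have
$$(1-gp^{p-1}T)^p+(-1)^p+(pT)^p=p^p\,T\,\Phi(T),$$
where $\Phi\in\mathbb Z[T]$ has degree $p-1$ and $\Phi\equiv T^{p-1}-g \pmod p$. Frobenius multiplies the roots of $T^{p-1}-g$ by $g$, so this polynomial is irreducible over $\mathbb F_p$. A root of $\Phi$ thus generates a field of degree $p-1$ in which $p$ is inert, and it is a unit at $p$. Clearing denominators prime to $p$ gives a solution of (1). ∎

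## 8. Proof of Theorem 2

Let $P\in F(K)$ satisfy $abc\neq0$. We may replace $K$ by $\mathbb Q(P)$. Let $D$ be the sum of the conjugates of $P$, let $\sum m_\xi(\xi)$ be its reduction, and put
$$\theta=\prod_{Q\in D}\frac{\zeta-x(Q)}{\zeta^{-1}-x(Q)}\in\mathbb Q(\zeta).\tag{10}$$
By Lemma 1, $\theta$ is a product of norms of admissible elements, so it is admissible. Since $\theta\bar\theta=1$, Lemma 2 gives $\theta\equiv\kappa\zeta^\nu\pmod p$.

Group the factors of (10) by reduction. Each group is rational over $M$. The points reducing to $0$ therefore contribute $\zeta^{2m_0}$ modulo $p$, and those reducing to $\infty$ contribute $1$. At a point reducing to $1$, the proof of Lemma 4 gives $x=(1-\tau^p)^{1/p}$, whence
$$v(x-1)=p\,v(\tau)-1\ge1+\frac2{p-1}.\tag{11}$$
Its factor is thus congruent to $(\zeta-1)/(\zeta^{-1}-1)=-\zeta$.

It follows that $g=\prod_{\xi\ \mathrm{ordinary}}(X-\xi)^{m_\xi}$ satisfies the hypotheses of Lemma 3. So the ordinary part of the reduction of $D$ is invariant under $\xi\mapsto1/\xi$. The same holds for $\sigma D$, for every $\sigma\in S_3$. Hence this ordinary part is invariant under all three transpositions.

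If it were zero, Proposition 2 would give $D=m_0P_0+m_1P_1+m_\infty P_\infty$, which is false. Let $\sigma$ be a transposition. Add trivial points to $D$ and to $\sigma D$ so that both reductions have multiplicity $\max(m_\xi,m_{\sigma\xi})$ at each $\xi\in\{0,1,\infty\}$. The two divisors now have the same reduction, with all multiplicities at most $d\le(p-1)/2$. Since the ordinary part is nonzero, the left side of (6) is at most $2d-1\le p-2$. By Proposition 2, the divisors are equal. Removing the trivial points gives $\sigma D=D$.

Thus, for each $\sigma\in S_3$, a unique automorphism of $K$ sends $P$ to $\sigma^{-1}P$. This defines a homomorphism $S_3\to\mathrm{Aut}(K)$. If it is not injective, then a $3$-cycle fixes $P$, and $P=(1:\zeta_3:\zeta_3^2)$. If it is injective, then $6\mid d$. In that case $p$ is not inert in $K$, since otherwise $\mathrm{Aut}(K)$ would be cyclic. ∎

## 9. Proof of Theorem 3

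Let $P=(x,y)\in F(K)$ satisfy $abc\ne0$, and put $\xi=\xi(P)$. Suppose that $P$ reduces to one and the same element of $\{0,1,\infty\}$ at all primes above $p$. After permuting and scaling the coordinates, we obtain a solution of (1), which Theorem 1 excludes. In particular, $\xi$ is ordinary when $p$ is inert.

**Part (a).** We first check that a $K$-regular inert prime is regular. An unramified cyclic extension of degree $p$ of $\mathbb Q(\zeta)$ would be split at the principal prime $(1-\zeta)$. It could not lie in $K(\zeta)$, which has a single prime above $p$. It would therefore give an unramified cyclic extension of degree $p$ of $K(\zeta)$, which is impossible.

Let $g\in\mathbb F_p[X]$ be the minimal polynomial of $\xi$, with degree $n$ and set of roots $Z$. Form the product (10) over all embeddings of $K$. By Lemma 2,
$$\big(g(\zeta)/g(\zeta^{-1})\big)^{d/n}=\kappa\zeta^\nu\quad\text{in }W[\zeta]/p.$$
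The $p$th power of $g(\zeta)/g(\zeta^{-1})$ is $1$, and $p\nmid d$. So this quotient is itself a constant times a power of $\zeta$.

Suppose that $Z$ is not stable under $S_3$. Then some $\sigma Z$ is a Frobenius orbit disjoint from $Z$. By Lemma 4, both consist of ordinary roots of $\phi$, so $2n\le p-3$. Lemma 3 then applies to $P$ and to all its images under $S_3$. It shows that $Z$ is stable under every transposition, a contradiction.

Hence $S_3$ acts on $Z$, and it commutes with Frobenius. The permutations of $Z$ commuting with Frobenius form a cyclic group, so the $3$-cycles fix $\xi$. Therefore $Z=\{\xi,1/\xi\}$ and $g=X^2-X+1$. This forces $d$ to be even and $p\equiv2\pmod3$, contrary to the hypothesis.

**Parts (b) and (c).** By Lemma 1, we may apply Lemma 2 to
$$\theta=\frac{(\zeta-x)(1-\bar x)}{(\zeta^{-1}-\bar x)(1-x)}.$$
Let $\nu$ be the resulting integer. Consider an embedding $K\to M$ for which $\xi$ is ordinary, and write $\bar\xi$ for the reduction of $\bar x$. For some constant $\kappa\neq0$, we have
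$$\zeta-\xi=\kappa\zeta^\nu(\zeta^{-1}-\bar\xi)\quad\text{in }W[\zeta]/p.$$
This relation involves at most four powers of $\zeta$, and $p\ge5$, so it holds term by term. It follows that $\nu\equiv1 \pmod p$ and $\xi\bar\xi=1$. Exchanging $x$ and $y$ gives $(1-\xi)(1-\bar\xi)=1$. Thus $\xi$ and $\bar\xi$ are the two distinct roots of $X^2-X+1$.

If $K$ is totally real, this is impossible. So $\xi\in\{0,1,\infty\}$ for every embedding. In these three cases $\theta$ is congruent modulo $p$ to $\zeta^2$, $-\zeta$ and $1$, using (11) for the second. As $\nu$ is independent of the embedding, so is $\xi$. This was excluded above, which proves (b).

Now let $K$ be CM, and let $\gamma$ be a $3$-cycle. The points $P$ and $\gamma P$ of $F(W)$ have the same reduction $\xi$. We have $\xi\notin\mathbb F_p$, because $\bar\xi\ne\xi$. Suppose that $\gamma P\ne P$. Choose $P_\xi=P$, and put $N=v(\tau(\gamma P))\geq1$.

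In the series (2) for $\gamma P$, the terms with $n\ge2$ have valuation greater than $N$. By (5), there is an $e\neq0$, independent of $r$, such that
$$p^{-N}\int_{\gamma P-P}\omega_r\equiv\frac e{r-\xi}\pmod p.$$
By Proposition 1, this element equals $\ell(\varepsilon_r)$ for a unit $\varepsilon_r$ of $O_K$. It is fixed by complex conjugation, because $\varepsilon_r/\bar\varepsilon_r$ is a root of unity. Taking $r=2$ and $r=3$, we see that conjugation fixes $(2-\xi)/(3-\xi)$, and hence $\xi$. This is a contradiction. So $\gamma P=P$, and $P=(1:\zeta_3:\zeta_3^2)$. ∎
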